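# Entanglement Growth after a Quench in the Lieb–Liniger Gas

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

An isolated quantum system which starts in a pure state remains pure, but its parts do not. The entropy $S_A$ of the reduced state in a region $A$ measures the entanglement that the dynamics has built up across the boundary of $A$. The problem is to compute $S_A$ from the Schrödinger equation when both the region and the time are large.

For integrable systems the expected answer is the *quasiparticle picture* of Calabrese and Cardy [6]. The initial state emits pairs with opposite rapidities, and a pair contributes when exactly one of its members is in $A$. Alba and Calabrese [3] made this quantitative for interacting models. For an interval of length $\ell$ they conjectured
$$S_A(t)\simeq\int\sigma(k)\,\min(\ell,\,2|v(k)|t)\,dk, \tag{1.1}$$
where $\sigma$ is the Yang–Yang entropy density of the stationary state and $v$ is its dressed velocity. Alba, Bertini and Fagotti [2] extended the conjecture to inhomogeneous states, where the quasiparticles follow curved trajectories.

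One approach to (1.1) is direct computation. It succeeded for free fermions [11] and for the Rule 54 automaton [17], which has special solvable quenches. A different approach exchanges space and time and gives the slopes of the Rényi entropies under further assumptions [4]. To our knowledge, the formula has not been proved for a Hamiltonian with a non-constant scattering phase. The difficulty is that the Bethe ansatz simplifies the dynamics but hides the tensor product which defines $S_A$. Doyon and Hübner [9] explain why even the motion of the quasiparticles is hard to extract from the Bethe wave functions. For the classical Toda lattice this motion was recently established in [1].

The same difficulty arises in relativistic factorizing scattering models. Building on Schroer [20] and Lechner [18], Cadamuro [5] characterized localized operators through their expansion in Zamolodchikov operators. Localization in a wedge corresponds to analyticity of the $S$-symmetric coefficients in a tube with ordered imaginary parts, and the two wedges are related by a product of $S$-factors. We transfer this idea to the Lieb–Liniger gas and use it to recover the tensor product. Our programme has three steps.

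First, we characterize localization in a half-line by analyticity. This splits the Zamolodchikov annihilator exactly into a left part and a right part. Second, we show that on large scales a spatial cut separates the annihilator modes along a curve in phase space. Third, we bound $S_A$ from both sides with a reference state built from pairs of modes.

The result is the formula of [2] for every repulsive coupling, every macroscopic time, every finite union of intervals, and every initial state with a pair structure (Theorem 4.4). We verify the pair structure for a quench from a product state, namely a condensate whose amplitude is continuous and piecewise exponential. Formula (1.1) follows when the slopes tend to zero after the scaling limit (Corollary 8.3). Amplitudes which are exactly constant on a macroscopic interval are not covered.

The paper is organized as follows. Section 2 fixes the framework and Section 3 treats localization. We formulate the theorem in Section 4 and prove its general part in Sections 5–7. Section 8 treats the condensate, and Section 9 gives conclusions and outlook. Two technical lemmas are proved in the appendices.

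## 2 General definitions

### 2.1 Hilbert space and Hamiltonian

We consider bosons on the line with
$$H=-\sum_j\partial_j^2+2c\sum_{i<j}\delta(x_i-x_j),\qquad c>0.$$
A symmetric function is determined by its values on $C_N=\{x_1<\dots<x_N\}$, so the Hilbert space is $\mathcal H=\bigoplus_NL^2(C_N)$. For an interval $I$, the operator $N_I$ counts the particles in $I$, and $\mathcal H_I\subset\mathcal H$ consists of the states with all particles in $I$.

A partition of $\mathbb R$ into intervals $I_0,\dots,I_r$ gives $\mathcal H=\bigotimes_j\mathcal H_{I_j}$. Including each factor in a separate copy of $\mathcal H$ gives an isometry $V:\mathcal H\to\mathcal H^{\otimes(r+1)}$, which we call the *release*. It does not change the entanglement between the factors. Vectors may always carry an additional tensor factor on which no operator acts.

### 2.2 Scattering function and $S$-symmetry

Let $\vartheta(k)=2\arctan(k/c)$ and $\varphi=\vartheta'=2c/(k^2+c^2)$. The scattering function is
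$$S(k)=\frac{k-ic}{k+ic}=-e^{i\vartheta(k)}=1-2c\int_0^\infty e^{-cr}e^{ikr}\,dr. \tag{2.1}$$
It defines a unitary representation of the permutation group,
$$(D(\pi)f)(k)=\prod_{i<j,\ \pi(i)>\pi(j)}S(k_{\pi(i)}-k_{\pi(j)})\;f(k_{\pi(1)},\dots,k_{\pi(N)}).$$
Its mean $P_N$ projects onto the *$S$-symmetric* functions. We use the unitary Fourier transform with kernel $e^{-ikx}$, and the following theorem [12, 15].

*The map $\psi\mapsto\Psi=\sqrt{N!}\,P_N\hat\psi$ is unitary from $L^2(C_N)$ onto the range of $P_N$. Its inverse is $\Psi\mapsto\sqrt{N!}\,\check\Psi|_{C_N}$, and it carries $H$ to multiplication by $\sum_jk_j^2$.*

We identify $\psi$ with $\Psi$. For any $g\in L^2(\mathbb R^N)$, let $\Gamma g$ be the state with transform $\sqrt{N!}\,P_N\hat g$. The product $\xi\star\zeta=\Gamma(\xi\otimes\zeta)$ is associative. It equals $\xi\otimes\zeta$ if $\xi\in\mathcal H_{<X}$ and $\zeta\in\mathcal H_{>X}$.

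### 2.3 Annihilators and conserved charges

The two Zamolodchikov annihilators are
$$z(k)\Psi=\sqrt N\,\Psi(k,\cdot),\qquad z'(k)\Psi=\sqrt N\,\Psi(\cdot,k).$$
We regard them as maps into $L^2(\mathbb R,dk;\mathcal H)$, where $y=i\partial_k$ denotes the variable conjugate to $k$. We put $z(f)=\int\overline{\hat f(k)}z(k)\,dk$. Then $z(f)^*=f\star(\cdot)$ and $\|z(f)\chi\|\le\|f\|\,\|N^{1/2}\chi\|$.

The charges are $Q[h]=\sum_jh(k_j)=z^*hz$. By $S$-symmetry,
$$z(k)=\Theta(k)z'(k),\qquad\Theta(k)=\prod_jS(k_j-k).$$
Space reflection exchanges $z(k)$ with $z'(-k)$, and $\Theta(k)$ with $\Theta(-k)^*$. Every statement below therefore has a mirror image.

Let $\beta(q,k)=\frac12(\vartheta(q-k)-\vartheta(q+k))$. Multiplication by $\prod_{i<j}e^{-i\beta(k_j,k_i)}$ maps the $S$-symmetric functions onto the antisymmetric ones. Hence
$$a(k)=G(k)^*z(k),\qquad G(k)=e^{iQ[\beta(\cdot,k)]},$$
are the annihilators of a fermionic Fock space. Our choice of $\beta$ gives $G(-k)=G(k)^*$.

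We call any product of $\Theta^{\pm1}$ and $G^{\pm1}$ a *string*. It has the form $E(k)=e^{iQ[\theta(\cdot,k)]}$, and we write $\theta_k'=\partial_k\theta(\cdot,k)$. For $\Theta$ one has $\theta_k'=-\varphi(\cdot-k)$.

### 2.4 Modes

Let $L\to\infty$ be the scale parameter. We fix a large $M$ and restrict all operators in this section and in Sections 5, 6 and 8 to $N\le ML$. For bounded families of vectors, $\chi\approx\chi'$ means $\|\chi_L-\chi_L'\|\to0$. Put $\mathbf q(h)=Q[h]/L$. We say that $\chi$ *has distribution* $\mu$ if $\mathbf q(h)\chi\approx\mu(h)\chi$ for all $h\in C_0(\mathbb R)$.

For a test function $g$, let $g_k(y)=L^{-1/2}e^{iky}g(y/L)$. The *modes* of a family $b(k)$ of annihilators are $b(k;g)=b(g_k)$. Here $k$ may depend on $L$, provided it converges. The function $\hat g_k$ has width $1/L$. So for $b=z,z',a$ we have, in norm,
$$[b(k;g),\mathbf q(h)]\to0,\qquad b(k;g)E(k')-e^{i\theta(k,k')}E(k')b(k;g)\to0. \tag{2.2}$$

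**Lemma 2.1.** *Suppose that $\int\|b(q)\chi\|^2dq\le\langle\chi,N\chi\rangle$, and that the modes of $b$ are bounded by a Schwartz seminorm of $g$, uniformly in $k$ and $L$. Then the same holds for $Eb$, and*
$$(Eb)(k;g)=E(k)\sum_{m\in\mathbb Z}e^{im\tau\mathbf q(\theta_k')}\,b(k;g^{(m)})+O(L^{-1/2}), \tag{2.3}$$
*with fixed $\tau>0$ and a rapidly decreasing sequence $g^{(m)}$ of Schwartz functions. If all $b(k;g^{(m)})\chi$ have distribution $\mu$, then*
$$(Eb)(k;g)\chi\approx E(k)\,b\big(k;g(\cdot-\mu(\theta_k'))\big)\chi. \tag{2.4}$$

*Proof.* We have $E(q)=E(k)e^{iL(q-k)\mathbf q(\theta_k')}+O(L|q-k|^2)$. By the Cauchy–Schwarz inequality the remainder contributes $O(L^{-1/2})$. If $\mathbf q(\theta_k')$ were a number $r$, the main term would be $E(k)b(k;g(\cdot-r))$. The spectrum of this operator lies in a fixed interval. On it we can write $\bar g(y-r)=\sum_me^{im\tau r}\bar g^{(m)}(y)$, by cutting off in $r$ and expanding in a Fourier series. This gives (2.3), and (2.4) follows. ∎

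Since $\|a(k;g)\|\le\|g\|$, the modes of $z$ and $z'$ are uniformly bounded.

Along a subsequence, every bounded family $\chi$ has a *semiclassical measure* $W\ge0$ [13]. It is defined by
$$\int h(k)\,\|z(k;g)\chi\|^2\frac{dk}{2\pi}=\frac1L\big\langle z\chi,\;g(y/L)h(k)\bar g(y/L)\,z\chi\big\rangle\to\int|g(y)|^2h(k)\,dW.$$
For unit vectors with a distribution, (2.4) gives $\limsup\|z(k;g)\chi\|\le\|g\|$. Hence $W\le dy\,dk/2\pi$.

### 2.5 Free coordinates

The following change of coordinates is due to [10], and its fixed-point form to [16].

**Lemma 2.2.** *Let $\nu:\mathbb R^2\to[0,1]$ be integrable. For each $x$ there is exactly one $\Phi(x,\cdot)\in L^1$ with*
$$\Phi(x,k)=\frac1{2\pi}\int_{-\infty}^{Y(x,k)}\nu(y,k)\,dy,\qquad Y(x,k)=x+\big(\varphi*\Phi(x,\cdot)\big)(k). \tag{2.5}$$
*It is increasing and continuous in $x$.*

*Proof.* Monotone iteration from $0$ gives a solution which increases with $x$. For two solutions, $\Delta=|\Phi-\Phi'|$ satisfies $\Delta\le\varphi*\Delta/2\pi$. Both sides have the same integral, so they are equal. Convolution with $\varphi/2\pi$ multiplies the Fourier transform by $e^{-c|r|}$, so $\Delta=0$. One-sided limits in $x$ are again solutions, which proves continuity. ∎

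We write $\Phi_t,Y_t$ for the solution belonging to $\nu(y-2kt,k)$. The *trajectory* $X_t(y,k)$ is defined by $Y_t(X_t,k)=y+2kt$.

## 3 Localization in a half-line

### 3.1 Analyticity

By (2.1), $D(\pi)$ acts in position space in two stages. It first gives the label $\pi(i)$ to the $i$-th coordinate, and then convolves with a finite measure. For each inverted pair, this convolution moves the larger label to the left and the smaller label to the right by a common amount. We call this the *support rule*.

**Lemma 3.1.** *A state $\Psi$ lies in $\mathcal H_{<X}$ if and only if $\check\Psi$ is supported in*
$$K_X=\{x:\ x_j+\dots+x_N\le(N-j+1)X\ \text{ for all }j\},$$
*that is, if and only if $e^{iX\sum k_j}\Psi$ belongs to the Hardy space of the tube $0<\operatorname{Im}k_1<\dots<\operatorname{Im}k_N$.*

*The space $\mathcal H_{<X}$ contains $\Gamma g$ for every $g$ supported in $(-\infty,X]^N$. It is invariant under $z(k)$ and $\Theta(k)$, and $z'(f)$ annihilates it if $\operatorname{supp}f\subset(X,\infty)$.*

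*Proof.* The moves in the support rule never increase a sum $x_j+\dots+x_N$. So for $g$ as stated, $P_N\hat g$ is the transform of a function supported in $K_X$. Conversely, $x_N\le X$ on $K_X$, so the restriction of such a function to $C_N$ lies in $\mathcal H_{<X}$. The Hardy space formulation is the Paley–Wiener theorem.

The conditions with $j\ge2$ show that $z(k)$ preserves $\mathcal H_{<X}$. The operator $\Theta(k)$ moves all coordinates to the left. The last claim is the condition with $j=N$. ∎

By associativity, $\xi\star(\cdot)$ acts only on the first factor of $\mathcal H_{<X}\otimes\mathcal H_{>X}$ whenever $\xi\in\mathcal H_{<X}$. This is the counterpart of wedge locality.

### 3.2 Splitting of the annihilator

Let $c_p$ be the permutation with $c_p(p)=1$ which preserves the order of the other indices. For $\psi\in L^2(C_N)$ put
$$z_I\psi=\sqrt{(N-1)!}\;(1\otimes P_{N-1})\sum_{p=1}^ND(c_p)\,(1_{x_p\in I}\,\psi)^\wedge .$$
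This is additive in $I$, and $z_{\mathbb R}=z$.

**Lemma 3.2.**

(i) *$z_{<X}=z|_{\mathcal H_{<X}}\otimes1$, and $z_{>X}=\Theta z'_{>X}$, where $z'_{>X}=1\otimes z'|_{\mathcal H_{>X}}$.*

(ii) *$z_{>X}\psi$ is supported in $y\ge X$.*

(iii) *$z_J^*e^{irk}z_I=0$ for disjoint intervals with $\operatorname{dist}(I,J)\ge|r|$.*

(iv) *$z(k)$ and $\Theta(k)$ never increase $N_{>X}$.*

*Proof.* Let $\xi\in\mathcal H_{<X}$ and $\zeta\in\mathcal H_{>X}$. Splitting the sum over $p$ gives
$$z_{<X}(\xi\otimes\zeta)=z\xi\star\zeta,\qquad z_{>X}(\xi\otimes\zeta)=\Theta\xi\star z\zeta=\Theta(\xi\star z'\zeta).$$
Also $\Theta(\xi\otimes\zeta)=\Theta\xi\star\Theta\zeta$. Now (i) and (iv) follow from Lemma 3.1 and its mirror image. Part (ii) holds because the label $1$ only moves to the right.

For (iii), let $I$ lie to the right of $J$. The matrix element between $\chi$ and $\psi$ is a sum of terms
$$\big\langle(1_{x_p\in J}\chi)^\wedge,\ e^{irk_p}D(\pi)(1_{x_q\in I}\psi)^\wedge\big\rangle,\qquad\pi(q)=p.$$
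On the left side, $x_1,\dots,x_p\le\sup J$. On the right side, consider the label among $1,\dots,p$ which starts furthest to the right. It starts to the right of $\inf I$. No smaller label stands after it, so the support rule can only move it to the right. It therefore ends to the right of $\inf I-|r|\ge\sup J$, and the term vanishes. ∎

### 3.3 Local charges

Let $Q_I[h]$ be the compression of $Q[h]$ to $\mathcal H_I$, acting on that tensor factor. We say that $h$ has *range* $d$ if it is the Fourier transform of a finite measure on $[-d,d]$. Such functions approximate every $h\in C_0+\mathbb C$ uniformly.

**Lemma 3.3.** *We have $Q_I[h]=z_I^*hz_I$. If $h$ has range $d$ and $J_m=I\cap[md,(m+1)d)$, then*
$$Q_I[h]=\sum_m\big(Q_{J_m\cup J_{m+1}}[h]-Q_{J_m}[h]\big). \tag{3.1}$$
*For one cut at $X$, the vectors $(Q[h]-Q_{<X}[h]-Q_{>X}[h])\chi$ and $((Q[h]\otimes1)V-VQ_{<X}[h])\chi$ have norm at most*
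$$2\|h\|_\infty\,\|N^{1/2}N_{[X-d,X+d]}^{1/2}\chi\|. \tag{3.2}$$

*Proof.* For $I=[X,X']$, the operator $z_I$ acts within $\mathcal H_{<X'}$, and there it equals $\Theta z'_{>X}$. Since $\Theta(k)$ is unitary, the first claim follows. In particular $z_I^*z_I=N_I$.

Formula (3.1) follows from Lemma 3.2(iii). The same lemma gives
$$z_{>X}^*hz_{<X}=z_{>X}^*hz_{[X-d,X]},\qquad z_{<X}^*hz_{>X}=z_{<X}^*hz_{[X,X+d]}.$$
These identities prove the first bound. The second bound is the first one, applied with the vacuum on the right. ∎

### 3.4 The string across a cut

The second part of the next lemma is an analogue of the Longo–Witten property [19].

**Lemma 3.4.** *Let $\Theta=\Theta(k)$ and $r>0$.*

(i) *$N_{<X}\le\Theta^*N_{<X}\Theta\le N_{<X+r}+2N/(cr)$.*

(ii) *If a number-conserving operator $T$ acts only on $\mathcal H_{>X}$, then so does $\Theta^*T\Theta$.*

*Proof.* (i) By Lemma 3.2(iv), the unitary $\Theta$ maps each subspace $\{N_{<X}\ge n\}$ into itself. This gives the first inequality. The operator $\sum_jx_j$ generates a common shift of all rapidities. Hence, on a dense set of vectors,
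$$\int(\Theta^*N_{<X}\Theta-N_{<X})\,dX=\sum_jx_j-\Theta^*\Big(\sum_jx_j\Big)\Theta=Q[\varphi(\cdot-k)]\le2N/c.$$
The integrand is nonnegative. Averaging over cuts in $[X,X+r]$ gives the second inequality.

(ii) Write $\lambda(\xi)=\xi\star(\cdot)$ for $\xi\in\mathcal H_{<X}$. Then $\Theta\lambda(\xi)\Theta^*=\lambda(\Theta\xi)$ acts on the left factor. So $T'=\Theta^*T\Theta$ commutes with $\lambda(\xi)$ and its adjoint. If $\xi'$ has at least as many particles as $\xi$, then for $\zeta,\zeta'\in\mathcal H_{>X}$,
$$\langle\xi'\otimes\zeta',T'\,\xi\otimes\zeta\rangle=\langle\zeta',T'\lambda(\xi')^*\lambda(\xi)\zeta\rangle=\langle\xi',\xi\rangle\langle\zeta',T'\zeta\rangle.$$
The other case follows by taking adjoints. ∎

## 4 The entanglement theorem

Let $\psi_L$ be unit vectors and $\psi_L(t)=e^{-iLtH}\psi_L$. Put $s(n)=-n\log n-(1-n)\log(1-n)$.

### 4.1 Conditions (P)

Let $\nu:\mathbb R^2\to[0,1]$ be even in $k$, with $\nu$ and $s(\nu)$ integrable. Put $K=(\nu/(1-\nu))^{1/2}$. Consider mutually anticommuting fermion fields $d_k(g)$, one for each $k\ne0$. The *pair vacuum* $\Omega_\nu$ is the quasi-free vector determined by
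$$d_{\pm\kappa}(g)\,\Omega_\nu=\pm\,d_{\mp\kappa}\big(K(\cdot,\kappa)\bar g\big)^*\Omega_\nu,\qquad\kappa>0. \tag{4.1}$$
This is the form of the boundary states of [14]. It gives $\|d_k(g)\Omega_\nu\|^2=\int|g|^2\nu(y,k)\,dy$.

**Definition 4.1.** The family $\psi_L$ fulfils (P) with occupation $\nu$ if the following holds.

**(P1)** *Bounds.* We have $\langle H\rangle\le CL$, $\langle N^3\rangle\le CL^3$ and $\langle\sum_jx_j^2\rangle\le CL^3$. Moreover, $N/L\to\iint\nu\,dy\,dk/2\pi$ in probability.

**(P2)** *Pairing.* There are finitely many open sets $\mathcal O_l\subset\{k\ne0\}$, symmetric in $k$ and covering almost all of $\mathbb R^2$, on which $K$ is finite and continuous. Fix $l$ and rapidities $k_1,\dots,k_m\in\{\pm\kappa_1,\dots,\pm\kappa_q\}$, with distinct $\kappa_i>0$. Let $g_i\in C_c^\infty$ vary subject to $\operatorname{supp}g_i\times\{k_i\}\subset\mathcal O_l$. Then the inner products of the vectors
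$$z(k_1;g_1)\cdots z(k_m;g_m)\psi_L$$
converge to those of $d_{k_1}(g_1)\cdots d_{k_m}(g_m)\Omega_\nu$, locally uniformly in the $\kappa_i$.

The same list of rapidities occurs on both sides of each inner product. So (P2) concerns only correlations which conserve the number of particles near each $k_i$. This restriction matters, because the other correlations contain strings, and strings are disturbed by a cut.

### 4.2 Conditions (H)

Write $\mathbf q_{\lessgtr x}(h)=Q_{\lessgtr Lx}[h]/L$. A bounded family $\chi$ is *regular at $x$* if
$$\lim_{\delta\to0}\limsup_{L\to\infty}L^{-1}\|N_{[L(x-\delta),L(x+\delta)]}\chi\|=0.$$
It is *sharp at $x$* if, in addition, there are measures $\mu_\lessgtr$ with $\mathbf q_{\lessgtr x}(h)\chi\approx\mu_\lessgtr(h)\chi$ for all $h\in C_0$.

**Definition 4.2.** The family fulfils (H) if $\psi_L(t)$ is sharp at $x$ for all $t$ and $x$, with $\mu_<=\Phi_t(x,k)\,dk$.

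### 4.3 Conditions (E)

**Definition 4.3.** The family fulfils (E) if, for every $t$ and every finite union $A$ of intervals, the entropy of $\psi_L(t)$ in $LA$ satisfies
$$\lim_{L\to\infty}\frac{S_{LA}}L=\iint s(\nu(y,k))\;\mathbf 1\big[X_t(y,k)\in A,\ X_t(y,-k)\notin A\big]\,\frac{dy\,dk}{2\pi}. \tag{4.2}$$

### 4.4 Statement of the theorem

For a number $\alpha>0$, consider the equation found in [8] for the quench from a condensate of density $\alpha^2$:
$$\log\eta=\log\frac{c^2\alpha^4}{k^2(k^2+c^2/4)}+\frac1{2\pi}\,\varphi*\log(1+\eta). \tag{4.3}$$
We shall see that it has exactly one solution with $\log(1+\eta)\in L^1$. Put $n(\alpha,k)=\eta/(1+\eta)$. Then $\sup\varphi*n<2\pi$, so the equation $u^{\rm dr}=u+\varphi*(nu^{\rm dr})/2\pi$ defines the usual dressing. We set
$$\rho=\frac{n\,1^{\rm dr}}{2\pi},\qquad\sigma=\frac{s(n)\,1^{\rm dr}}{2\pi},\qquad v=\frac{(2k)^{\rm dr}}{1^{\rm dr}}.$$

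We call an amplitude $\alpha(x)>0$ *admissible* if it is square integrable and $\log\alpha$ is continuous and piecewise linear, with finitely many slopes, none of them zero. An example is $e^{-|x|}$. The *condensate* is the normalized coherent state with components proportional to $\prod_j\alpha(x_j/L)$. It is a product state across every cut.

**Theorem 4.4.** *Let $c>0$.*

(i) *(P) implies (H).*

(ii) *(P) implies (E).*

(iii) *A condensate with admissible amplitude fulfils (P), with*
$$\nu(Y_0(x,k),k)=n(\alpha(x),k),\qquad Y_0(x,k)=x+\int_{-\infty}^x\varphi*\rho(\alpha(x'),\cdot)(k)\,dx'.$$
*Consequently, writing $x_t(x,k)=X_t(Y_0(x,k),k)$,*
$$\lim_{L\to\infty}\frac{S_{LA}}L=\iint\sigma(\alpha(x),k)\;\mathbf 1\big[x_t(x,k)\in A,\ x_t(x,-k)\notin A\big]\,dx\,dk.$$

## 5 Modes and cuts

We fix $x$, put $X=Lx$, and omit the cut from the subscripts. By Lemmas 2.1 and 3.2, the modes of $z_<$, $z'_>$ and $z_>$ are uniformly bounded.

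### 5.1 Commutation with the local charges

**Lemma 5.1.** *Let $h\in C_0+\mathbb C$. On families regular at $x$,*
$$\mathbf q(h)\approx\mathbf q_<(h)+\mathbf q_>(h),\qquad V\mathbf q_<(h)\approx(\mathbf q(h)\otimes1)V,\qquad V\mathbf q_>(h)\approx(1\otimes\mathbf q(h))V.$$
*The operators $\mathbf q_\lessgtr(h')$, $\Theta(k)$, $z_<(k;g)$, $z'_>(k;g)$ and $z(k;g)$ preserve regularity at $x$ and commute asymptotically with $\mathbf q_\lessgtr(h)$. Every $Q_I[h]/L$ preserves regularity at $x$.*

*Proof.* We may assume that $h$ and $h'$ have range $d$. The three relations follow from (3.2).

We check regularity first. By (3.1), $Q_I[h]$ maps $\{N_{J'}\le n\}$ into $\{N_J\le n\}$, where $J'$ is the interval $J$ enlarged by $2d$. For $\Theta$ we use Lemma 3.4(i) with $r=\delta L$. By Lemma 3.2(iv), $z_<$ does not increase $N_{[X-\delta L,X]}$, and it commutes with $N_{[X,X+\delta L]}$. The case of $z'_>$ is the mirror image.

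The operators $z_<(k;g)$ and $\mathbf q_<(h')$ commute exactly with $\mathbf q_>(h)$. They commute asymptotically with $\mathbf q_<(h)$, as one sees by applying $V$ and using (2.2). Again the right side is the mirror image.

Next consider $\Theta$, which commutes with $Q[h]$. Let $\iota$ be the inclusion of $\mathcal H_{>X}$ in $\mathcal H$. Lemma 3.4(ii) gives
$$\Theta^*Q_>[h]\Theta-Q_>[h]=1\otimes\iota^*\Theta^*(Q_>[h]-Q[h])\Theta\iota.$$
We have $Q[h]-Q_>[h]=z^*hz_<+z_<^*hz_{[X,X+d]}$. On a vector $u$ this is bounded by $C\sqrt L\,\|N_{<X+d}^{1/2}u\|$. By Lemma 3.4(i),
$$\iota^*\Theta^*N_{<X+d}\Theta\iota\le N_{[X,X+d+\delta L]}+C/\delta.$$
So $\Theta$ commutes asymptotically with $\mathbf q_>(h)$ on regular families, and by additivity with $\mathbf q_<(h)$.

Finally, $z=z_<+\Theta z'_>$. Formula (2.3) expresses the modes of the last term through operators already treated. ∎

### 5.2 Position of a mode

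**Lemma 5.2.** *Let $\chi$ be sharp at $x$, and put $Y(k)=x+\varphi*\mu_<(k)$. Let $g\in C_c^\infty$. If $\operatorname{supp}g$ lies to the right of $Y(k)$, then $z_<(k;g)\chi\approx0$. If it lies to the left, then $z_>(k;g)\chi\approx0$.*

*Proof.* The first factor of $V\chi$ has distribution $\mu_<$. By (2.4),
$$Vz_<(k;g)\chi\approx\big(\Theta(k)\,z'(k;g(\cdot+\varphi*\mu_<(k)))\otimes1\big)V\chi.$$
In the first case the translated function is supported in $(x,\infty)$, so this vanishes by Lemma 3.1.

For the second case put $\mu=\mu_<+\mu_>$ and $\tilde g=g(\cdot+\varphi*\mu(k))$. Lemma 5.1 and (2.4) give $z_>(k;g)\chi\approx\Theta(k)z'_>(k;\tilde g)\chi$. Moreover,
$$Vz'_>(k;\tilde g)\chi\approx\big(1\otimes\Theta(k)^*z(k;\tilde g(\cdot-\varphi*\mu_>(k)))\big)V\chi.$$
The last test function is supported in $(-\infty,x)$. So this vanishes by the mirror image of Lemma 3.1. ∎

### 5.3 Release of modes

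Let $\chi$ be sharp at cuts $x_1<\dots<x_r$, with curves $Y^1,\dots,Y^r$. Put $Y^0=-\infty$ and $Y^{r+1}=\infty$. Let $z_j,a_j$ act on the $j$-th factor after the release, $0\le j\le r$.

**Proposition 5.3.** *Fix rapidities $k_i$ and indices $j_i$. Let $g_i\in C_c^\infty$ vary with support in $(Y^{j_i}(k_i),Y^{j_i+1}(k_i))$. Then the inner products of the vectors $\prod_iz(k_i;g_i)\chi$ differ by $o(1)$ from those of*
$$\prod_iz_{j_i}\big(k_i;g_i(\cdot+u_{j_i}(k_i))\big)V\chi,\qquad u_0=0,\quad u_j=Y^j-x_j.$$
*The same holds with $a_j$ in place of $z_j$, and with other smooth functions $r_j$ in place of $u_j$.*

*Proof.* Consider first one cut. Whenever $g_i$ lies to the right of the curve, use (2.4) to replace $z(k_i;g_i)$ by $\Theta(k_i)z'(k_i;g_i(\cdot+\varphi*\mu(k_i)))$. Move all strings to the left with (2.2). This produces a unitary factor which does not depend on the $g_i$ and drops out of the inner products.

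Starting next to $\chi$, replace each $z$ by $z_<$ and each $z'$ by $z'_>$. All intermediate vectors are sharp, by Lemma 5.1. The first replacement is justified by Lemma 5.2. For the second, write $z'=z'_>+\Theta^*z_<$ and apply (2.4) and Lemma 5.2 to the last term.

Now $V$ carries $z_<$ and $z'_>$ to $z\otimes1$ and $1\otimes z'$. Converting $z'$ to $z$ in the second factor leaves the net translation $\varphi*\mu-\varphi*\mu_>=\varphi*\mu_<$.

For several cuts, release the last interval first and repeat the argument in the other factor. A further use of (2.4) and (2.2) replaces $z_j$ by $a_j$. ∎

## 6 (P) ⇒ (H)

### 6.1 The fixed-point equation

**Lemma 6.1.** *Let unit vectors $\chi$ be sharp at $x$, with a semiclassical measure $W$ of total mass $\lim\langle N\rangle/L$. Then $\mu_\lessgtr(dk)=W(\{y\lessgtr Y(k)\},dk)$.*

*Proof.* Let $h\ge0$ be smooth with compact support. Let $|g|\le1$ be supported to the left of $Y(k)$ for all $k\in\operatorname{supp}h$. By Lemma 5.2 and dominated convergence,
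$$W(|g|^2h)=\lim L^{-1}\|h^{1/2}\bar g(y/L)z_<\chi\|^2\le\lim L^{-1}\|h^{1/2}z_<\chi\|^2=\mu_<(h).$$
A fine partition of unity in $k$ gives $W(\{y<Y\},dk)\le\mu_<$. Likewise $W(\{y>Y\},dk)\le\mu_>$. The curve has $W$-measure zero, and the mass of $\mu_<+\mu_>$ is at most that of $W$. So both inequalities are equalities. ∎

### 6.2 Time evolution

We have $z(q)e^{-itH}=e^{-itq^2}e^{-itH}z(q)$. Expanding $q^2$ around $k$ gives, in norm,
$$z\big(k;g(\cdot-2kt)\big)\,e^{-iLtH}=e^{-iLtk^2}e^{-iLtH}z(k;g)+O(L^{-1/2}). \tag{6.1}$$
Hence (P2) holds for $\psi=\psi_L(t)$, with each test function translated by $2k_it$. Put $W_t=\nu(y-2kt,k)\,dy\,dk/2\pi$.

Let $g$ and the real function $h$ be smooth, with $\operatorname{supp}g\times\operatorname{supp}h$ inside one of the transported sets $\mathcal O_l$. Put $T=g(y/L)h(k)\bar g(y/L)$ and $\mathbf w=z^*Tz/L$. We claim that
$$\mathbf w\psi\approx W_t(|g|^2h)\,\psi. \tag{6.2}$$
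Let $T_i$ act on the $i$-th rapidity and let $\pi$ be the transposition of $1$ and $2$. On the $N$-particle space,
$$\langle(z^*Tz)^2\rangle=N\langle T_1^2\rangle+N(N-1)\langle T_1D(\pi)T_1D(\pi)\rangle.$$
Since $S$ is smooth, $D(\pi)T_1D(\pi)=T_2+O(1/L)$. Therefore
$$\langle\mathbf w^2\rangle=\iint h(k)h(k')\,\|z(k';g)z(k;g)\psi\|^2\,\frac{dk\,dk'}{(2\pi)^2}+o(1).$$
By (P2) the integrand factorizes in the limit when $|k|\ne|k'|$. So the variance of $\mathbf w$ tends to zero, which proves (6.2).

### 6.3 Sharpness

Pass to a subsequence along which the rescaled mean particle densities converge vaguely. Then $\psi$ is regular outside a countable set. Let $\mathcal D$ be a countable dense set of regular points.

Consider the operators $\mathbf q_{<x}(h)$ for $x\in\mathcal D\cup\{\infty\}$, where $h$ runs through $1$ and a countable dense set of real functions in $C_0$. They commute asymptotically on families which are regular on $\mathcal D$. For equal cuts this is Lemma 5.1. For $x<x'$, (3.2) writes $\mathbf q_{<x'}$ as $\mathbf q_{<x}$ plus an operator on another tensor factor, up to a negligible error.

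Along a further subsequence, their joint moments in $\psi$ converge to those of a probability measure $\mathbb P$ on a compact metrizable space. A point $m$ of this space assigns a value $m(x,h)$ to each operator. By regularity, $m(\cdot,1)$ is $\mathbb P$-almost surely continuous at every point of $\mathcal D$.

Let $F$ be a polynomial in these operators. Lemma 5.1 and (6.2) give
$$\langle F\psi,\mathbf wF\psi\rangle=\langle F^*F\psi,\mathbf w\psi\rangle+o(1)=W_t(|g|^2h)\,\|F\psi\|^2+o(1).$$
Fix $m$ in the support of $\mathbb P$ with the continuity just stated. Choose polynomials with $|F_i|^2\mathbb P\to\delta_m$. A diagonal sequence $F_i\psi_{L_i}(t)$ is then sharp at every point of $\mathcal D$, with the values $m$. Its semiclassical measure is $W_t$, which has full mass by (P1).

Lemmas 6.1 and 2.2 now force $m(x,h)=\int h\,\Phi_t(x,k)\,dk$. For $h=1$ this follows by comparing masses on the two sides of the cut. So $\mathbb P$ is a point mass, and it does not depend on the subsequence.

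Since $\Phi_t$ is continuous in $x$, the family $\psi$ is regular everywhere. We may therefore include any given point in $\mathcal D$. This proves Theorem 4.4(i). ∎

## 7 (P) ⇒ (E)

### 7.1 Comparison with a reference state

Release $\psi_L(t)$ at the boundary points of $LA$. Each factor is a fermionic Fock space. Put the factors belonging to $A$ first, and attach the usual parity factors to the $a_j$. The product becomes the Fock space over a direct sum of copies of $L^2(\mathbb R)$. The inner products in Proposition 5.3 are unchanged.

Let $\varrho$ be the resulting pure state, and $\omega$ any density matrix with $\langle-\log\omega\rangle_\varrho<\infty$. Monotonicity of relative entropy gives
$$0\le\langle-\log\omega_A\rangle_\varrho-S_{LA}\le\langle-\log\omega\rangle_\varrho. \tag{7.1}$$
Indeed, the middle expression is the relative entropy of the restrictions to $A$, and the last one is that of the full states. The same principle underlies the extremality of Gaussian states [21]. We construct $\omega$ with a small right side.

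### 7.2 Blocks of modes

Fix $\varepsilon>0$. The set where $X_t(y,k)$ or $X_t(y,-k)$ lies in $\partial A$ is a finite union of continuous curves. Choose a finite union $\mathcal K\subset\{k>0\}$ of closed grid squares which avoid these curves, each contained in some $\mathcal O_l$. We choose it so that the integrals of $\nu$ and $s(\nu)$ over the rest of the half-plane are below $\varepsilon$.

Next fix $\lambda\in(0,1/4)$, and refine the grid until $K$ oscillates by at most $\lambda$ on each square. Finally fix a large integer $p$.

For a square $I\times J$ of side $\ell$, take the plane waves on $LI$ with momenta $\pm k$, where $k\in J\cap(2\pi/\ell L)\mathbb Z$. With half-open squares, all these functions are orthonormal. Group the positive momenta into *windows* of $p$ consecutive values, discarding fewer than $p$ values per square.

A window with lowest momentum $k$ consists of the functions $(g^m)_k$, where
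$$g^m=\ell^{-1/2}\,1_I\,e^{2\pi imy/\ell},\qquad0\le m<p.$$
Its mirror window consists of the $(\bar g^m)_{-k}$. Together they form a *block*. There are $L|\mathcal K|/(2\pi p)+O(1)$ blocks.

On each square, $X_t(y,k)$ stays in one interval of the partition, and so does $X_t(y,-k)$. We place the window and its mirror in the corresponding factors. In factor $j$ we also multiply all Fourier transforms by $e^{-iL\Xi_j(q)}$, where $\Xi_j'(q)=2qt-r_j(q)$. This preserves orthonormality. Up to a common phase and an error $o(1)$, it translates the test functions of a window by $2kt-r_j(k)$.

We now combine (H), Proposition 5.3, (6.1) and (P2). They give the following statement.

> *On the operators of a block which conserve the particle numbers of both windows, $\varrho$ converges to $\Omega_\nu$, uniformly over the blocks.*

To see this, note that these operators are spanned by the expressions $(\prod a)^*(\prod a)$ appearing in the inner products. The functions $g^m$ may be approximated by smooth ones, because $\|a(f)\|\le\|f\|$.

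### 7.3 The reference state on a block

Let $K_0$ be a value of $K$ on the square, and put $\nu_0=K_0^2/(1+K_0^2)$. Denote the modes of the two windows by $d_{\pm,m}$. The operators
$$B_{\pm,m}=(1+K_0^2)^{-1/2}\big(d_{\pm,m}\mp K_0\,d_{\mp,m}^*\big)$$
are $2p$ fermion modes. By (4.1), $\|B_{\pm,m}\Omega_\nu\|\le\lambda$.

Let $\omega'$ be the state in which each $B$-mode is independently occupied with probability $\lambda$. Let $\omega_{\rm bl}$ be its average over the phase rotations of the two windows. The pinching inequality gives $\omega_{\rm bl}\ge\omega'/(p+1)^2$.

The operator $\log\omega_{\rm bl}$ conserves both particle numbers, so its expectation may be computed in $\Omega_\nu$. By operator monotonicity of the logarithm,
$$\limsup\,\langle-\log\omega_{\rm bl}\rangle\le2\log(p+1)+Cp\lambda\log(1/\lambda). \tag{7.2}$$

The restriction $\omega_\pm$ of $\omega_{\rm bl}$ to one window has independent occupations with probability $\nu_0(1-\lambda)+(1-\nu_0)\lambda$. The actual mean occupations are $\nu_0+O(\lambda)+o(1)$. Hence
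$$\langle-\log\omega_\pm\rangle=p\,\big[s(\nu_0)+O(\lambda\log(1/\lambda))\big]+o(1). \tag{7.3}$$

### 7.4 The remaining modes

Let $\gamma_j$ be the one-particle density matrix of factor $j$, and $\gamma_j'$ its compression to the modes not used so far. On these modes we take the quasi-free state with one-particle density matrix $\gamma_j'$. It contributes $\operatorname{Tr}s(\gamma_j')$ to $\langle-\log\omega\rangle$.

By (P1) and the convergence on the blocks, $\sum_j\operatorname{Tr}\gamma_j'\le C\varepsilon L$ for large $L$. Let $w=1+|k|^{1/2}+|y/L|^{1/2}$. Lemma A.1 gives $\operatorname{Tr}\gamma_jw\le CL$. The Golden–Thompson inequality and a Laplace transform bound $\operatorname{Tr}w^{-5}$ by its phase space integral, which is $CL$. By Hölder's inequality,
$$\operatorname{Tr}\gamma_j'^{\,5/6}\le\operatorname{Tr}\gamma_j^{5/6}\le(\operatorname{Tr}\gamma_jw)^{5/6}(\operatorname{Tr}w^{-5})^{1/6}\le CL.$$
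Since $s(n)\le Cn^{11/12}$, the Cauchy–Schwarz inequality yields
$$\operatorname{Tr}s(\gamma_j')\le C\varepsilon^{1/2}L. \tag{7.4}$$

### 7.5 Conclusion of the proof

Let $\omega$ be the product of the states just defined. They are all even. So $\log\omega$ is the sum of their logarithms, and $\omega_A$ is the product of their restrictions. By (7.2) and (7.4),
$$\limsup L^{-1}\langle-\log\omega\rangle\le C|\mathcal K|\Big(\frac{\log(p+1)}p+\lambda\log\frac1\lambda\Big)+C\varepsilon^{1/2}.$$

The same bound covers the contribution to $\langle-\log\omega_A\rangle$ from the remaining modes and from the blocks lying entirely in $A$. The blocks with exactly one window in $A$ contribute (7.3). After division by $L$, their sum is a Riemann sum for (4.2) over $\mathcal K$ and its mirror image.

We insert this in (7.1) and let $L\to\infty$, $p\to\infty$, $\lambda\to0$ and $\varepsilon\to0$, in this order. This proves Theorem 4.4(ii). ∎

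## 8 Examples of paired states

A condensate with admissible amplitude satisfies the three bounds in (P1), and $N/L\to\int\alpha^2$. It is regular everywhere.

The terms in (3.1) are bounded by Poisson variables, and terms on disjoint intervals are independent. So $Q_I[h]$ has variance $O(L)$ when $h$ has finite range. The condensate is therefore sharp everywhere along subsequences. We pass to subsequences freely, since all limits will be identified.

### 8.1 An exact pair relation

Write $\check z(y)$ for the inverse Fourier transform of $z(k)$.

**Lemma 8.1.** *Let $\psi$ be a coherent state whose one-particle function is $e(x)=e_0e^{wx}$ for $x<X$, with $w>0$. Then for $y<X$,*
$$\check z(y)\psi=e(y)\psi-e(y)\int_{-\infty}^y2\big(1-e^{-c(y-y')/2}\big)\,e(y')\,\check z(y')^*\psi\,dy'. \tag{8.1}$$

*Proof.* Both sides act to the left of $X$. So we may take $X=0$, and $e=0$ to the right. Put $a_j=w-ik_j$. By Lemma B.1, the transform of $\psi$ is, up to normalization,
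$$\Psi_N=\frac1{\sqrt{N!}}\Big(\frac{e_0}{\sqrt{2\pi}}\Big)^N\prod_j\frac1{a_j}\prod_{i<j}\frac{(a_j-a_i)(a_i+a_j+c)}{(a_j-a_i+c)(a_i+a_j)}.$$
With $u=w-ik$ it follows that
$$z(k)\Psi=\frac{e_0}{\sqrt{2\pi}}\,\frac{R(u)}u\,\Psi,\qquad R(u)=\prod_j\frac{(a_j-u)(a_j+u+c)}{(a_j-u+c)(a_j+u)}.$$
Let $R_j$ be the same product without its $j$-th factor, and note that $R_j(-u)=1/R_j(u)$. By $S$-symmetry,
$$z(f)^*\Psi=\frac{\sqrt{2\pi}}{e_0}\sum_j\frac{\hat f(k_j)\,a_j}{R_j(a_j)}\,\Psi.$$

For $y<0$ we compute the Fourier integral by closing the $u$-contour to the left. The enclosed poles are $0$ and the $-a_j$. This gives
$$\check z(y)\Psi=e(y)\Psi-e_0\sum_j\frac{2c\,e^{(w+a_j)y}}{(2a_j+c)\,R_j(a_j)}\,\Psi.$$
Comparing the last two formulas proves (8.1), because
$$\frac{2c}{a(2a+c)}=\int_0^\infty2(1-e^{-cr/2})\,e^{-ar}\,dr.\qquad∎$$

**Proposition 8.2.** *Let $\alpha$ be admissible, with $\alpha(x)=\alpha_0e^{wx}$ for $x<x_*$. Then the condensate fulfils (P2) on $\{y<x_*,\ k\ne0\}$, with*
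$$K(y,k)^2=\frac{c^2\alpha(y)^4}{k^2(k^2+c^2/4)}. \tag{8.2}$$

*Proof.* Integrate (8.1) against $\overline{g_k(y)}$, with $k\ne0$ and $\operatorname{supp}g\subset(-\infty,x_*)$. The first term tends to zero. In the second term, two integrations by parts evaluate the $y$-integral, with an error of $L^2$-norm $O(1/L)$. Thus
$$z(k;g)\psi\approx z\Big(-k;\ \frac{c\,\alpha^2}{k(k-ic/2)}\,\bar g\Big)^*\psi.$$

Now pass to $a$, using (2.3) and its adjoint. The translation $\mu(\theta_k')$ belonging to $G$ is even in $k$. Since $G(-k)^*=G(k)$, the strings cancel by (2.2). With all functions of $y$ translated by this common amount,
$$a(\pm\kappa;g)\psi\approx\lambda_\pm\,a(\mp\kappa;K\bar g)^*\psi,$$
where the phases $\lambda_\pm$ do not depend on $g$.

The anticommutator of the two operators which annihilate $\psi$ in these relations must tend to zero. This forces $\lambda_++\lambda_-\to0$. After absorbing a phase into $a(-\kappa;\cdot)$, we obtain (4.1).

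Modes at different rapidities anticommute asymptotically, and (4.1) determines all correlation functions. Converting back to $z$ with (2.4) and (2.2) proves the claim. ∎

### 8.2 The condensate

**The local occupation.** Take the state of Proposition 8.2. Choose $x_*$ so large that $x+(2/c)\int_{-\infty}^x\alpha^2<x_*$ for the points $x$ under consideration. Then the curve $Y(x,\cdot)$ lies in the region where (8.2) holds. The semiclassical measure has full mass by Lemma A.1.

Since $\partial_y\log(1+K^2)=4wK^2/(1+K^2)$, Lemma 6.1 gives $\mu_<=\Phi(x,k)\,dk$ with
$$\Phi(x,k)=\frac{\log(1+\eta)}{8\pi w},\qquad\eta=K(Y(x,k),k)^2.$$
Inserting $Y=x+\varphi*\Phi$ into (8.2) shows that $\eta$ solves (4.3) with $\alpha=\alpha(x)$.

The solution is unique. For two solutions, $\Delta=|\log(1+\eta)-\log(1+\eta')|$ satisfies $\Delta\le\varphi*\Delta/2\pi$, and so vanishes as in Lemma 2.2.

The representation through $Y$ shows that $n(\alpha,k)$ is continuous and increasing in $\alpha$. Comparing masses gives $\int\log(1+\eta)\,dk=4\pi\alpha^2$. So (4.3) implies, for bounded $\alpha$,
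$$n(\alpha,k)\le\frac{C\alpha^4}{k^2(1+k^2)}. \tag{8.3}$$

By (2.5), an increment of $\Phi$ satisfies $2\pi\,\delta\Phi=\bar n\,(\delta x+\varphi*\delta\Phi)$, where $\bar n$ lies between the occupations at the two endpoints. Since $\sup\varphi*n<2\pi$, this gives $\partial_x\Phi=\rho(\alpha(x),\cdot)$. In particular $\int\rho\,dk=\alpha^2$.

**A general admissible amplitude.** Let $I$ be an interval on which $\log\alpha$ is linear with positive slope. On $I$ the amplitude agrees with one of the kind just treated. The two condensates have the same tensor factor in $\mathcal H_{LI}$. So they have the same local charges in $I$, and the same released state.

If the slope is negative, we reflect the released state. Reflection exchanges $z$ and $z'$. By (2.4) these differ by a translation of the test functions, which is even in $k$ because $\rho$ is even. The inner products in (P2) for the pair vacuum are invariant under $k\to-k$ and covariant under $y\to-y$.

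Additivity of the local charges now shows that the condensate is sharp with the curves $Y_0$ of Theorem 4.4(iii). These are even in $k$. We apply Proposition 5.3 to the given state and to the comparison state. This transfers (P2) to each set
$$\mathcal O_I=\{(Y_0(x,k),k):\ x\in\operatorname{int}I,\ k\ne0\},$$
with the stated $\nu$.

Finally, $dy=1^{\rm dr}dx$ along $Y_0$. Therefore $\iint\nu\,dy\,dk/2\pi=\int\alpha^2$. The function $s(\nu)$ is integrable by (8.3) and $s(n)\le Cn^{1/3}$. The same change of variables turns (4.2) into the formula of Theorem 4.4(iii). ∎

### 8.3 The homogeneous limit

**Corollary 8.3.** *For the amplitude $\alpha_0e^{-w|x|}$, an interval $A$ of length $\ell$ and $t\ge0$,*
$$\lim_{w\to0}\ \lim_{L\to\infty}\frac{S_{LA}}L=\int\sigma(\alpha_0,k)\,\min\big(\ell,\,2|v(\alpha_0,k)|\,t\big)\,dk.$$

*Proof.* Put $n=n(\alpha_0,\cdot)$ and $\nu_w(u,k)=\nu(Y_0(0,k)+u,k)$. Then $\nu_w\le n$, and $\nu_w\to n$ pointwise as $w\to0$. By (2.5), the function $Z_w(x,k)=Y_t(x,k)-Y_0(0,k)-2kt$ solves
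$$Z_w=x-2kt+\frac1{2\pi}\,\varphi*\int_0^{Z_w}\nu_w(u,\cdot)\,du.$$
The right side is a contraction in the supremum distance, with constant at most $\sup\varphi*n/2\pi<1$. Also $kn\in L^1$ by (8.3). Hence $Z_w\to1^{\rm dr}(x-vt)$ uniformly in $k$.

Let $A=[x_1,x_2]$. The point $(u,k)$ contributes to (4.2) when $u$ lies between $Z_w(x_1,k)$ and $Z_w(x_2,k)$, but not between $Z_w(x_1,-k)$ and $Z_w(x_2,-k)$. Since $1^{\rm dr}$ is even and $v$ is odd, the measure of this set of $u$ tends to $1^{\rm dr}\min(\ell,2|v|t)$. This measure is uniformly bounded, and $s(\nu_w)\le Cn^{1/3}$ is integrable in $k$. Dominated convergence completes the proof. ∎

## 9 Conclusions and outlook

We have derived the quasiparticle formula for the von Neumann entropy from the dynamics of the repulsive Lieb–Liniger gas. It holds for all paired states, including the condensates with admissible amplitude. The occupation function found by a saddle-point argument in [8] arises here from the exact relation (8.1).

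The form of the amplitude enters only through that relation. A proof of (P2) for constant or general smooth amplitudes would extend the theorem to them, and would remove the iterated limit in Corollary 8.3. We have not obtained such a proof.

The comparison (7.1) is specific to the von Neumann entropy. The Rényi entropies are expected to follow a different law [4], and would require estimates on the exponential scale.

## Appendix A Moment bounds

**Lemma A.1.** *Assume the three bounds in (P1), and fix $t$ and an interval $I$. Let $\chi$ be the release of $\psi_L(t)$, and let $b=z$ or $b=a$ act on the factor belonging to $LI$. Then*
$$\big\langle b\chi,\ (1+|k|^{1/2}+|y/L|^{1/2})\,b\chi\big\rangle\le CL.$$

*Proof.* The bounds persist at time $Lt$, because $H$ dominates the kinetic energy and $|\frac d{dt}\langle\sum x_j^2\rangle|\le4\langle\sum x_j^2\rangle^{1/2}\langle H\rangle^{1/2}$. For the same reason, the mean particle density is at most $\langle N\rangle^{1/2}\langle H\rangle^{1/2}\le CL$.

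Let $h=1-\cos rk\ge0$. In the decomposition of $\langle Q[h]\rangle$ along $LI$ and its complement, the diagonal terms are nonnegative. By Lemma 3.2(iii), the cross terms involve only particles within $|r|$ of the boundary. Hence
$$\langle Q_{LI}[h]\rangle\le\tfrac12r^2\langle H\rangle+CL|r|.$$
Also $\langle Q_{LI}[h]\rangle\le2\langle N\rangle$. Integration against $|r|^{-3/2}dr$ bounds the moment of $|k|^{1/2}$.

By Lemma 3.2(ii), $\|1_{y<-R}\,z\chi\|^2\le\langle N_{<-R}\rangle$. The mirror bound holds for $z'$ and $y>R$. For every string, $E^*yE-y$ is bounded by $CN$. So a smooth cutoff in $y$ on the scale $R$ commutes with $E$ up to $CN/R$. Therefore
$$\|1_{|y|>2R}\,b\chi\|^2\le C\langle N_{|x|>R}\rangle+C\langle N^3\rangle/R^2\le CL^3/R^2,$$
which bounds the moment of $|y/L|^{1/2}$. ∎

## Appendix B A summation formula

The following identity appears in the work of Le Doussal and Calabrese [7] on the KPZ equation. Its left side is the sum over permutations in the transform of $\prod_je^{wx_j}1_{x_j<0}$.

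**Lemma B.1.** *For $a_j=w-ik_j$,*
$$\sum_\pi D(\pi)\prod_{j=1}^N\frac1{a_1+\dots+a_j}=\prod_j\frac1{a_j}\prod_{i<j}\frac{(a_j-a_i)(a_i+a_j+c)}{(a_j-a_i+c)(a_i+a_j)}.$$

*Proof.* We use induction on $N$ and sort the permutations by $l=\pi(N)$. Note that $S(k_j-k_l)=(a_j-a_l-c)/(a_j-a_l+c)$. After division by the right side, the claim becomes $\sum_lt_l=\sum_ja_j$, where
$$t_l=a_l\prod_{j\ne l}\frac{(a_l+a_j)(a_l-a_j+c)}{(a_l+a_j+c)(a_l-a_j)}.$$
Consider the form
$$(2u+c)\prod_j\frac{(u+a_j)(u-a_j+c)}{(u+a_j+c)(u-a_j)}\,du.$$
It is invariant under $u\to-c-u$, and it has residue $2c\,t_l$ at both $a_l$ and $-c-a_l$. At infinity its coefficient of $du/u$ is $4c\sum_ja_j$. The residue theorem gives the claim. ∎
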